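\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calo}{\mathcal O}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\ $\blacksquare$\medskip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{center}
{\LARGE\bf Sasaki-Einstein structures\\[2mm] on contact manifolds}
\end{center}
\begin{center}
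Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.15\linewidth}
\begin{minipage}[t]{0.7\linewidth}
{\bf Abstract}\\
A compact Sasakian manifold is the link of an algebraic cone, and its
CR-structure determines this cone. We study what is determined by the
contact structure alone. We prove that a compact contact manifold, of any
dimension, carries only finitely many families of Sasaki-Einstein
structures: their cones form a bounded family, and their volumes take
finitely many values. The proof gives an explicit lower bound for the
volume in terms of a contact invariant. It combines an effective base point
free theorem on orbifolds with a Floer theory defined directly on the
singular cone. We also show that boundedness fails without the Einstein
condition.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Sasaki-Einstein manifolds and algebraic cones}

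This paper is about the Sasaki-Einstein metrics compatible with a given
contact structure. A Sasakian structure on a manifold $M$ of dimension
$2n-1$ is a K\"ahler cone structure on $M\times\R^{>0}$. It is
Sasaki-Einstein when the cone is Ricci-flat. Our Sasakian manifolds are
compact and connected, and $n\geq 2$. Adding a vertex to the cone produces a
normal affine variety $X$ with a torus action, {\bf the algebraic cone of
$M$}.

A Sasakian manifold has an underlying CR-structure, an underlying contact
structure and an underlying smooth structure. Ornea and Verbitsky proved that
the first of these determines $X$ (\cite[Theorem 1.3]{OV1}; see also
\cite{OV2}). The last one determines very little. Both $S^2\times S^3$ and
$S^5$ carry infinitely many families of Sasaki-Einstein metrics, with volumes
tending to zero (\cite{GMSW}, \cite{CS2}). We show that the contact structure
suffices to restore finiteness.

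\begin{definition}
A set of algebraic cones is {\bf bounded} if its members, with their torus
actions, occur as fibres of finitely many algebraic families over bases of
finite type. Two Sasakian manifolds are {\bf deformation equivalent} if, after
a diffeomorphism, they are joined by a smooth path of Sasakian structures.
\end{definition}

\begin{theorem}\label{main}
Let $(M,\mathcal H)$ be a compact connected contact manifold. Consider all
Sasaki-Einstein structures on $M$ with contact distribution $\mathcal H$.
\begin{description}
\item[(i)] Their volumes take only finitely many values.
\item[(ii)] Their algebraic cones form a bounded set.
\item[(iii)] They lie in finitely many deformation classes.
\end{description}
\end{theorem}

One cannot ask for uniqueness. The Sasaki-Einstein manifolds $Y^{p,q}$ of
\cite{GMSW} with a fixed $p$ are contactomorphic (\cite{BP}), and their
volumes depend on $q$. Nor can one drop the Einstein condition and keep only
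the topological constraint which it imposes on the cone. This constraint is
expressed as follows.

\begin{definition}\label{fano}
Let $M$ be a Sasakian manifold with contact form $\eta$ and Reeb field $\xi$.
We call $M$ {\bf Fano} if its open cone carries a nowhere vanishing
holomorphic $n$-form $\Omega$ with $\Lie_\xi\Omega=2\pi\sqrt{-1}\,r\,\Omega$
and $r>0$. Its {\bf normalized volume} is
\[
\nu(M):=r^n\int_M\eta\wedge(d\eta)^{n-1}.
\]
\end{definition}

Every simply connected Sasaki-Einstein manifold is Fano.

\begin{theorem}\label{unbounded}
There is a compact contact manifold of dimension $11$ carrying a sequence of
Fano Sasakian structures whose algebraic cones do not form a bounded set.
\end{theorem}

We prove Theorem \ref{main} in Subsection \ref{s:finite} and Theorem
\ref{unbounded} in Subsection \ref{s:example}.

\subsection{Contact invariants and the volume}

Ornea and Verbitsky asked when a contact structure admits a compatible
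Sasakian metric (\cite[Subsection 1.2]{OV1}). Theorem \ref{main} concerns the
size of the set of such metrics. By a theorem of Xu and Zhuang (\cite{XZ}),
Sasaki-Einstein cones of a given dimension are bounded once their volumes
stay away from zero. So the real issue is the following.

\begin{question}
Can a sequence of Sasaki-Einstein metrics on a fixed contact manifold have
volumes tending to zero?
\end{question}

The answer is negative, and it is quantitative.

\begin{definition}
Let $M$ be a Fano Sasakian manifold which is {\bf quasi-regular}, that is,
its Reeb flow is periodic. Rescale $\eta$ so that the flow is an effective
action of $S^1=\R/\mathbb Z$; then $r$ is a positive integer. Let $M^\zeta$ be
the fixed set of $\zeta\in S^1$, and let $\Lambda$ be the finite set of those
$\zeta$ for which $M^\zeta\neq\emptyset$. The {\bf mean Betti number} of $M$ is
\[
\beta(M):=\frac1r\sum_{\zeta\in\Lambda}\dim H^*(M^\zeta/S^1;\Q).
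\]
\end{definition}

For example, $\beta=1$ for all weighted spheres.

\begin{theorem}\label{invariance}
Contactomorphic simply connected quasi-regular Fano Sasakian manifolds have
the same mean Betti number.
\end{theorem}

\begin{theorem}\label{volume}
A quasi-regular Fano Sasakian manifold satisfies
\[
\nu(M)\geq\left(\frac{r}{n^n\,|\Lambda|}\right)^{n}
\geq\frac{1}{(n^n\beta(M))^{n}}.
\]
\end{theorem}

Theorem \ref{volume} is proved in Section \ref{s:volume} and Theorem
\ref{invariance} in Section \ref{s:floer}. It follows that a simply connected
contact manifold of Sasaki-Einstein type has a well defined invariant $\beta$,
and that every compatible Sasaki-Einstein metric, quasi-regular or not,
satisfies
\begin{equation}\label{bound}
\Vol(M)\geq\frac{\Vol(S^{2n-1})}{(n^{n+1}\beta)^{n}}.
\end{equation}

\begin{remark}
Contact invariants have been used before to separate particular families of
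Sasaki-Einstein metrics. Boyer, Macarini and van Koert did this for Brieskorn
links, using symplectic homology of the Milnor fibre and the mean Euler
characteristic (\cite{BMK}). For toric manifolds, see \cite{BP} and
\cite{AMM}. McLean (\cite{ML}) related the contact structure of an arbitrary
isolated singularity to its minimal discrepancy, which detects the lowest
index of a Reeb orbit; for cones, see \cite{LZ}. To bound the volume we have to
count all the orbits, without signs, and without assuming that the cone has a
smoothing or a crepant resolution.
\end{remark}

\begin{remark}
Several ideas are borrowed. Section \ref{s:volume} adapts Koll\'ar's proof of
effective base point freeness (\cite{Ko}), with a quasi-polynomial in place of
the Hilbert polynomial. Lemma \ref{model} is an analytic form of the theorem
of Grinberg, Kazhdan and Drinfeld on arc spaces (\cite{GK}, \cite{Dr}). That
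the Reeb symmetry should prevent cancellation between orbits goes back to
\cite[Section 2.9]{EGH}. For smooth manifolds with a $\C^*$-action, questions
of this kind are studied through equivariant Floer theory in \cite{LJ} and
\cite{RZ}. The example in Theorem \ref{unbounded} uses a projective manifold
with small dual variety; the symplectic significance of such manifolds was
found in \cite{BC} and \cite{BJ}.
\end{remark}

\section{Sasakian manifolds and their cones}

The material of this section is standard; see \cite{BG}, \cite{OV1},
\cite{CS1}.

\subsection{The cone as a symplectization}

Let $M$ be a Sasakian manifold, $X^\circ=M\times\R^{>0}$ its open cone, $I$
the complex structure and $h$ half the square of the radial coordinate. The
form $\lambda=h\eta$ is a constant multiple of $d^ch$, the K\"ahler form is
$\omega=d\lambda$, and $h$ is the Hamiltonian of the Reeb field $\xi$. We denote the Reeb flow by
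$\rho_t$; it is holomorphic on $X^\circ$. Replacing $(\eta,\xi,h)$ by
$(\eta/c,c\xi,ch)$ changes neither $\lambda$ nor $I$ nor $\nu(M)$.

The pair $(X^\circ,\lambda)$ depends only on the co-oriented contact
structure. Any positive contact form $\alpha$ defines a function $h_\alpha$ on
$X^\circ$ by $\lambda=h_\alpha\alpha$.

The algebraic cone is $X=X^\circ\cup\{x\}$. The closure of the Reeb flow is a
compact torus $T$, and $X$ embeds $T$-equivariantly into some $\C^m$, with
$x=0$.

\begin{claim}\label{approx}
Let $M$ be a Fano Sasakian manifold. Then $M$ has quasi-regular Fano Sasakian
structures with the same contact distribution and with normalized volume
arbitrarily close to $\nu(M)$.
\end{claim}

\pf Every $\xi'\in\Lie T$ close to $\xi$ is the Reeb field of a Sasakian
structure with the same CR-structure and the same complex cone
(\cite[Theorem 6.4]{OV1}). Its contact form is $\eta/\eta(\xi')$. The form
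$\Omega$ is an eigenvector of $T$, so $r$ is a linear function of $\xi'$.
Hence $\nu$ is continuous in $\xi'$, and we take $\xi'$ rational.\eop

\begin{claim}\label{SE}
The universal cover $\tilde M$ of a Sasaki-Einstein manifold is compact and
Fano, and $\nu(\tilde M)=n^n\Vol(\tilde M)/\Vol(S^{2n-1})$.
\end{claim}

\pf Compactness is Myers' theorem. The open cone of $\tilde M$ is simply
connected and Ricci-flat, so it has a parallel holomorphic volume form. This
form is homogeneous of degree $n$, which gives $r=n/2\pi$. The Riemannian
volume is a universal multiple of $\int\eta\wedge(d\eta)^{n-1}$, and this
integral equals $(2\pi)^n$ for the round sphere.\eop

\subsection{Quasi-regular cones}\label{s:qr}

Let $M$ be quasi-regular and Fano, with Reeb flow of period $1$. The circle
action extends to a $\C^*$-action, and $\C[X]=\bigoplus_{j\geq0}R_j$ with
$R_0=\C$. The quotient $D=[X^\circ/\C^*]$ is a smooth Deligne-Mumford stack of
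dimension $n-1$ with projective coarse space. It has an ample line bundle $L$
with $H^0(D,L^j)=R_j$. The form $\Omega$ gives $K_D\cong L^{-r}$. We also have
\begin{equation}\label{degree}
\int_M\eta\wedge(d\eta)^{n-1}=c_1(L)^{n-1}
=\lim_{j\to\infty}\frac{n!}{j^n}\dim(R_0\oplus\dots\oplus R_j).
\end{equation}

\section{The volume of an algebraic cone}\label{s:volume}

We keep the notation of Subsection \ref{s:qr}, identify $\Lambda$ with a set
of roots of unity, and put $N=|\Lambda|$.

\subsection{Euler characteristics}

\begin{lemma}\label{recurrence}
Let $\mu:S\to D$ be a morphism from a smooth proper Deligne-Mumford stack, and
$P$ a line bundle on $S$. If the function $\chi(j)=\chi(S,P\otimes\mu^*L^j)$
vanishes at $nN$ consecutive integers, then it vanishes identically.
\end{lemma}

\pf Let $\sigma$ be the shift operator, $(\sigma\chi)(j)=\chi(j-1)$. Suppose
that homogeneous functions of degrees $d_1,\dots,d_s>0$ have no common zero in
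$X^\circ$. Their Koszul complex is an exact complex of vector bundles on $D$,
so
\[
(1-\sigma^{d_1})\cdots(1-\sigma^{d_s})\chi=0.
\]
We can find $n$ such functions of the same degree. Therefore the minimal
polynomial annihilating $\chi$ has only roots of unity as its roots, each with
multiplicity at most $n$.

Let $\zeta\notin\Lambda$. Then $\zeta$ moves every point of $X^\circ$. Hence at
each point some homogeneous function of a degree $d$ with $\zeta^d\neq1$ does
not vanish. Finitely many of these functions have no common zero, and the
corresponding relation shows that $\zeta$ is not a root. Thus $\chi$ satisfies
a linear recurrence of order at most $nN$ with non-zero extreme
coefficients.\eop

\subsection{An effective base point free theorem}

Let $B(d)\subset D$ be the common zero locus of $R_1,\dots,R_d$. We use the
Kawamata-Viehweg vanishing theorem for smooth Deligne-Mumford stacks with
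projective coarse space (\cite{MO}): if a divisor is $\Q$-linearly equivalent
to the sum of the canonical class, an ample class and a simple normal crossing
divisor with coefficients in $[0,1)$, then it has no higher cohomology.

\begin{proposition}\label{bpf}
Let $d\geq nN$. Then $B(d)\neq D$, and no irreducible component of $B(d)$ is
contained in $B(nd)$.
\end{proposition}

\pf For $j\geq0$ we have $\chi(D,L^j)=\dim R_j$ by vanishing. So the first
assertion follows from Lemma \ref{recurrence}.

Let $\mathfrak a$ be the ideal generated by $R_1,\dots,R_d$. A
$\C^*$-equivariant log resolution of $\mathfrak a$ on $X^\circ$, which is an
isomorphism outside its zero locus, gives a morphism $\mu:D'\to D$. We write
$L$ for $\mu^*L$ and use additive notation. Then
\[
\mathfrak a\calo_{D'}=\calo(-F),\qquad F=\sum f_iF_i,\qquad
K_{D'}=-rL+\sum k_iF_i,
\]
where the $F_i$ are the components of $\mu^{-1}(B(d))$, $f_i>0$ and
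$k_i\geq0$. The divisor $dL-F$ is nef. Indeed, at any given point some
generator of $\mathfrak a$, of degree $e\leq d$, does not vanish as a section
of $eL-F$. Hence $eL-F$, and so $dL-F$, has non-negative degree on each curve
through this point.

Choose small generic rational numbers $p_i>0$ such that
$\frac12L-\sum p_iF_i$ is ample. Fix a component $Z$ of $B(d)$ and put
\[
c=\min_{\mu(F_i)=Z}\frac{k_i+1-p_i}{f_i}.
\]
The minimum is attained at a single index, say $i=0$. The number $c$ is
positive and less than the log canonical threshold of $\mathfrak a$ at the
generic point of $Z$. In particular $c\leq\operatorname{codim}Z\leq n-1$. Let
\[
\Theta=cF+\sum p_iF_i,\qquad E=\sum k_iF_i-\lfloor\Theta\rfloor+F_0.
\]
The coefficient of $F_0$ is zero both in $E$ and in the fractional part
$\{\Theta\}$. The positive part of $E$ is $\mu$-exceptional. The negative part
consists of divisors whose images do not contain $Z$.

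For $j\geq(n-1)d$ the class
\[
A_j=(j+r)L-\Theta
=\big(j+r-cd-\tfrac12\big)L+c(dL-F)+\big(\tfrac12L-\textstyle\sum p_iF_i\big)
\]
is ample, and $E-F_0+jL=K_{D'}+A_j+\{\Theta\}$. Apply the vanishing theorem on
$D'$ and, after adjunction, on $F_0$. We obtain that the restriction
\[
H^0(D',E+jL)\longrightarrow H^0(F_0,(E+jL)|_{F_0})
\]
is surjective, and that its target has dimension $\chi(F_0,(E+jL)|_{F_0})$.

This dimension is positive for some large $j$. To see it, take a high power of
a homogeneous function which vanishes on the image of the negative part of $E$
but not on $Z$. By Lemma \ref{recurrence}, the dimension is therefore positive
for some $j$ with
\[
(n-1)d\leq j<(n-1)d+nN\leq nd.
\]
For this $j$ there is a section of $E+jL$ which does not vanish identically on
$F_0$. As the positive part of $E$ is exceptional, the section comes from an
element of $R_j$. This element does not vanish identically on $Z$.\eop

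\noindent{\bf Proof of Theorem \ref{volume}:} By Proposition \ref{bpf} and
induction, $B(n^{i+1}N)$ has dimension at most $n-2-i$. So $B(d)$ is empty for
$d=n^nN$. Then $\C[X]$ is finite over the subalgebra generated by
$R_1,\dots,R_d$, and there are $n$ algebraically independent homogeneous
functions of degree at most $d$. Counting monomials in them, we find that the
limit in \eqref{degree} is at least $d^{-n}$. This is the first inequality. The
second one holds because each $\zeta\in\Lambda$ contributes at least $1$ to
$r\beta(M)$.\eop

\section{Floer trajectories in an algebraic cone}\label{s:avoid}

We want to do Floer theory on $X^\circ$, using the given complex structure
near the vertex. The danger is that trajectories may run into $x$. The usual
index hypotheses which prevent this need not hold for a Fano cone. Instead we
use the fact that the boundary of an irreducible complex analytic family has
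real codimension at least two.

\subsection{Holomorphic discs near the vertex}

Fix $q>2$. Let $\Delta$ be the closed unit disc, and $\calo^k$ the Banach space
of holomorphic maps $\Delta\to\C^k$ of Sobolev class $W^{1,q}$. A {\bf disc in
$X$} is an element of $\calo^m$ with values in $X\subset\C^m$.

\begin{lemma}\label{model}
Let $u_0$ be a disc in $X$ which is holomorphic in a neighbourhood of
$\Delta$, with $x\notin u_0(\partial\Delta)$. Then there exist an open set
$P_0$ in a finite-dimensional vector space, analytic subsets
$Z\subset A\subset P_0$, a ball $\mathcal V\subset\calo^n$ and a holomorphic
embedding $\Phi:P_0\times\mathcal V\to\calo^m$ with the following properties.
\begin{description}
\item[(i)] $\Phi(A\times\mathcal V)$ is a neighbourhood of $u_0$ in the space
of discs in $X$.
\item[(ii)] For $a\in A$, the disc $\Phi(a,g)$ passes through $x$ if and only
if $a\in Z$.
\item[(iii)] There is a linear map $\pi:\C^m\to\C^n$, whose restriction to $X$
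is a local biholomorphism along the boundaries of these discs, such that the
derivative of $\pi\Phi$ in $g$ is injective with image of finite codimension
in $\calo^n$.
\end{description}
\end{lemma}

\pf There are finitely many polynomial vector fields on $\C^m$ which are
tangent to $X$, vanish at $x$, and span $TX^\circ$ at each point. Let
$\theta_1,\dots,\theta_n$ be generic linear combinations of them, and $\pi$ a
generic linear map. At each point of $X^\circ$, the vanishing of
$\det(\pi\theta_1,\dots,\pi\theta_n)$ is a condition of complex codimension one
on these choices. So we may assume that this determinant has no zeros on the
real curve $u_0(\partial\Delta)$. For small $g\in\calo^n$ and $w\in\calo^m$
close to $u_0$, put
\[
(g\cdot w)(t)=\exp(g_1(t)\theta_1)\circ\dots\circ\exp(g_n(t)\theta_n)\,(w(t)).
\]
The map $g\cdot w$ has values in $X$, or passes through $x$, exactly when $w$
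does.

The derivative of $g\mapsto\pi(g\cdot u_0)$ at $0$ is multiplication by a
holomorphic matrix which is invertible on $\partial\Delta$. It is injective,
and its image has a finite-dimensional complement $P\subset\calo^n$. By the
inverse function theorem, each element of $\calo^m$ close to $u_0$ is uniquely
written as $g\cdot w$, with $g$ small, $w$ close to $u_0$, and
$\pi(w-u_0)\in P$.

For $a$ in a small neighbourhood $P_0$ of $0\in P$, the boundary loop of
$\pi u_0+a$ has a unique lift to $X$ close to $u_0|_{\partial\Delta}$. This
lift depends holomorphically on $a$. Let $w_a\in\calo^m$ be its Cauchy
integral, so that $\pi w_a=\pi u_0+a$. Let $A$ be the set where all negative
Fourier coefficients of the lift vanish. It is analytic, and the maps $w_a$,
$a\in A$, are precisely the discs in $X$ close to $u_0$ with $\pi(w-u_0)\in P$.
The set $Z$ of those $a\in A$ for which $w_a$ passes through $x$ is the image
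of the analytic set $\{(a,t): w_a(t)=x\}$ under a proper projection. Hence it
is analytic. Take $\Phi(a,g)=g\cdot w_a$. Its derivative in $g$, followed by
$\pi$, is again multiplication by a holomorphic matrix invertible on
$\partial\Delta$.\eop

\subsection{Trajectories avoid the vertex}

Let $M$ be a simply connected Fano Sasakian manifold. The form $\Omega$
trivializes the canonical bundle of $X^\circ$, so periodic Hamiltonian orbits
have integral Conley-Zehnder indices. The {\bf action} of a loop $\gamma$ is
$\int H\,dt-\int\gamma^*\lambda$.

Fix a small neighbourhood $U=\{h<\varepsilon_0\}$ of $x$, a number $c>0$, and
an interval $W$ with closure in $(0,c)$. We consider equations
\begin{equation}\label{floer}
\partial_su+J_{p,s,t}\big(\partial_tu-X_{H_{p,s,t}}\big)=0,\qquad
u:\R\times S^1\to X^\circ,
\end{equation}
where $p$ is a finite-dimensional parameter and the structures $J$ are
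compatible with $\omega$. We assume that
\begin{itemize}
\item $H=c$ and $J=I$ on $U$, while $H=0$ and $J=I$ outside a compact subset
of $X$;
\item the trajectories join orbits with action in $W$, and the action increases
along them by at most a small error, so that it stays close to $W$;
\item all orbits of the limiting Hamiltonians with action close to $W$ have
action in $W$, are non-degenerate, and lie outside $\bar U$.
\end{itemize}
The differentials, module structures, continuation maps and chain homotopies
of Section \ref{s:floer} are defined by countably many such equations, and this
collection is closed under breaking. When an equation is invariant under
translation, its moduli space is understood modulo $\R$.

\begin{proposition}\label{avoid}
Let $J$ be generic outside $U$. Then the trajectories in any moduli space of
dimension at most $1$ stay in a compact subset of $X^\circ$. Consequently,
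these spaces have the usual compactifications by broken trajectories.
\end{proposition}

\pf {\bf Step 1: limits of trajectories.} Replace $h$ inside $U$ by its
regularized maximum with $\delta(1+|z|^2)$, for a small $\delta>0$. We get a
strictly plurisubharmonic function $\psi_1$, equal to $h$ outside $U$ and to
$\delta(1+|z|^2)$ near $x$. Let $Y\to X$ be a resolution obtained by blowing up
an ideal $(g_1,\dots,g_s)$ with zero set $\{x\}$. Adding to $\psi_1$ a small
multiple of $\log\sum|g_j|^2$, cut off near $x$, gives a function $\psi_2$
whose K\"ahler form extends to a K\"ahler form on $Y$. Let $\lambda_1$,
$\lambda_2$ be obtained from $\psi_1$, $\psi_2$ as $\lambda$ is obtained from
$h$.

In $U$, equation \eqref{floer} is the Cauchy-Riemann equation. So it is the
same equation for $d\lambda$, $d\lambda_1$ and $d\lambda_2$, and by Stokes'
theorem a trajectory in $X^\circ$ has the same energy for all three forms. Thus
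our trajectories have bounded energy in $Y$. They stay in a compact subset of
$Y$ by the maximum principle for $h$. We may therefore apply Gromov-Floer
compactness in $Y$ (\cite{MS}).

The form $\lambda_1$ is smooth on $Y$. Its differential is non-negative on
complex lines, and positive away from the exceptional set. Hence all bubbles
lie over $x$. The action defined by $\lambda_1$ stays close to $W$ along the
trajectories. So breaking occurs only at orbits with action in $W$, and never
at the constant loops of action $0$ or $c$.

Project to $X$. A subsequence of any sequence of trajectories converges,
uniformly on compact sets after translations, to a broken trajectory. Its
components are continuous maps $u:\R\times S^1\to X$ which solve
\eqref{floer} outside $u^{-1}(x)$ and are holomorphic near this set. The set
$u^{-1}(x)$ is compact because the asymptotic orbits lie outside $\bar U$, and
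so it is finite by the identity theorem. If it is non-empty, we call $u$ a
{\bf singular limit}. Near each point of $u^{-1}(x)$, a singular limit is a
uniform limit of holomorphic maps which avoid $x$.

{\bf Step 2: the index of singular limits.} Let $\kappa$ be the Fredholm index
of \eqref{floer} on $X^\circ$, including the parameter $p$. It depends only on
the equation and the asymptotic orbits. We claim that, for generic $J$, the
singular limits with these asymptotics are covered by countably many manifolds
of dimension at most $\kappa-2$.

Let $u$ be a singular limit. Surround the points of $u^{-1}(x)$ by disjoint
closed discs $\Delta_i$ with rational centres and radii, such that
$u(\Delta_i)\subset U$. Each $u|_{\Delta_i}$ lies in a chart $\Phi_i$ given by
Lemma \ref{model}. It corresponds to a point of $Z_i$ in the closure of
$A_i\setminus Z_i$. This point belongs to an irreducible component $A_i'$ of
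$A_i$ not contained in $Z_i$. Decompose $A_i'\cap Z_i$ into countably many
complex manifolds, and let $S_i$ be the one containing our point. Then
\begin{equation}\label{drop}
\dim_\C S_i\leq\dim_\C A_i'-1.
\end{equation}
By separability, countably many choices of $(\Delta_i,\Phi_i,S_i)$ suffice for
all $u$ and all $J$.

Fix one choice, and let $\Sigma$ be the cylinder with the interiors of the
$\Delta_i$ removed. Consider \eqref{floer} for maps $\Sigma\to X^\circ$ of
class $W^{1,q}$, with the following boundary condition: the loop on
$\partial\Delta_i$ is the boundary of a disc in $\Phi_i(S_i\times\mathcal V_i)$.
These maps form a Banach manifold, and the problem is Fredholm. Indeed,
trivialize $TX^\circ$ along $\partial\Delta_i$ by $d\pi$. If the linearized
boundary condition consisted of the boundary values of $\calo^n$, we would get
a Cauchy-Riemann operator on the whole cylinder, by gluing in trivial bundles
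over the discs. By Lemma \ref{model} (iii), the actual condition differs from
this one by finitely many dimensions.

The index is $\iota+2\sum\dim_\C S_i$, where $\iota$ is the index with the
points $a_i\in A_i$ held fixed. The number $\iota$ is locally constant as a
function of the map and of the $a_i$. Move each $a_i$ to a nearby smooth point
of $A_i'\setminus Z_i$ which lies on no other component of $A_i$, and adjust the
map near $\partial\Sigma$ accordingly. Near such a point,
$\Phi_i(A_i'\times\mathcal V_i)$ is the manifold of all holomorphic discs in
$X^\circ$. The boundary value problem with $A_i'$ in place of $S_i$ is then
equivalent to the ordinary problem on the whole cylinder, at a map with values
in $X^\circ$. Therefore
\[
\kappa=\iota+2\sum\dim_\C A_i'.
\]
By \eqref{drop}, our problem has index at most $\kappa-2$.

It is regular for generic $J$ by the usual argument (\cite{FHS}). The lift of
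$u$ to $Y$ is a Floer trajectory which is not independent of $s$. So it has
regular points, in the sense of \cite{FHS}, arbitrarily near its ends, and
hence outside $U$. An element of the cokernel of the universal linearized
operator solves the adjoint equation in the interior of $\Sigma$. Variations
of $J$ near the regular points force it to vanish on an open set, and then it
vanishes everywhere by unique continuation. The Sard-Smale theorem proves the
claim.

{\bf Step 3: conclusion.} If the equation is translation invariant, then so is
the set of its singular limits, and $\R$ acts on this set freely. A non-empty
set with a free $\R$-action is uncountable, so Step 2 gives $\kappa\geq3$. If
the equation is not translation invariant, Step 2 gives $\kappa\geq2$. In both
cases a singular limit has expected dimension at least $2$. The other
components of a broken trajectory have expected dimension at least $0$. Hence
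no singular limit occurs in the closure of a moduli space of dimension at most
$1$. In particular there are no bubbles, and the convergence of Step 1 takes
place in $X^\circ$.\eop

\section{Contact invariance of the mean Betti number}\label{s:floer}

In this section $M$ is a simply connected quasi-regular Fano Sasakian
manifold, with Reeb flow $\rho_t$ of period $1$ and with cone $X$.

\subsection{Equivariant Floer cohomology of the cone}

Given $c>0$, choose a smooth non-increasing function $\phi$ on $[0,\infty)$
which equals $c$ on $[0,\frac14]$, is concave on $[\frac14,\frac12]$, satisfies
$\phi''>0$ on $(\frac12,1)$, and vanishes on $[1,\infty)$. Let $\alpha$ be a
positive contact form on $M$ which is a constant multiple of the contact form
of some quasi-regular Fano Sasakian structure. This structure need not be the
one which defines $X$. Consider the Hamiltonian $H=\phi(h_\alpha)$. It equals
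$c$ on $U$, if $U$ is small.

The non-constant $1$-periodic orbits of $H$ are the closed Reeb orbits of
$\alpha$, run backwards. An orbit of period $\tau$ lies on a level
$h_\alpha=y$ with $\phi'(y)=-\tau$, and has action $\phi(y)-y\phi'(y)$. This
expression is at least $c$ for $y\leq\frac12$, and it decreases to $0$ on
$[\frac12,1]$. So the critical values of the action in $(0,c)$ form a discrete
set. Each of them corresponds to a single period $\tau$, and to a Morse-Bott
manifold of orbits $M^\tau$, the fixed set of the time $\tau$ Reeb flow. The
critical value is
\begin{equation}\label{action}
\min_{y\in[1/2,1]}(\phi(y)+\tau y)\in[\tau/2,\tau].
\end{equation}
Every period $\tau<c$ occurs.

The group $G=S^1$ acts on loops by rotation. When $\alpha=\eta$ we also use
$G=T^2$, where the second circle acts through $\rho_t$. Note that this action
preserves $H$ and $I$. We write $H^*(BT^2;\Q)=\Q[e_1,e_2]$, with $e_2$
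corresponding to the second circle.

Let $W=(a,b)$ with $0<a<b<c$, where $a$ and $b$ are not critical values. We
define the equivariant Floer cohomology $\HF^W_G(H)$, with rational
coefficients, by the Borel construction (\cite{BO}, \cite{Hu}, \cite{LJ}).
Take a product $E$ of large odd-dimensional spheres with a free $G$-action,
and a Morse function on $E/G$. Choose an equivariant family $(H_z,J_z)$,
$z\in E$. Here $H_z$ is a small perturbation of $H$, supported near the orbits
with action in $W$, and $J_z=I$ on $U$ and near infinity. The generators are
the $G$-orbits of pairs $(z,\gamma)$, where $z$ lies over a critical point and
$\gamma$ is an orbit of $H_z$ with action in $W$. The differential counts pairs
consisting of a gradient line $z(s)$ and a solution of \eqref{floer} for
$(H_{z(s)},J_{z(s)})$. In each degree the cohomology stabilizes as the spheres
grow. The result is a graded $H^*(BG)$-module.

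This construction and the proofs of the properties below use only moduli
spaces of dimension at most $1$. By Proposition \ref{avoid}, they apply to
$X^\circ$ just as they do to a smooth exact symplectic manifold.

\begin{description}
\item[(F1)] For $a<b<b'$ there is an exact triangle of $H^*(BG)$-modules
relating the intervals $(a,b)$, $(a,b')$ and $(b,b')$.

\item[(F2)] For $H'\leq H$ there is a continuation map
$\HF^W_{S^1}(H')\to\HF^W_{S^1}(H)$. These maps are functorial and commute with
the triangles. Such a map is an isomorphism if $H'$ and $H$ are joined by a
monotone path of Hamiltonians of the above form for which $a$ and $b$ are never
critical values (see \cite{BPS}).

\item[(F3)] There is a Gysin exact sequence
\[
\HF^W_{T^2}(H)\stackrel{e_2}{\longrightarrow}\HF^W_{T^2}(H)
\longrightarrow\HF^W_{S^1}(H).
\]

\item[(F4)] Suppose that $W$ contains one critical value, corresponding to the
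period $\tau$. Then $\HF^W_G(H)\cong H^*_G(M^\tau;\Q)$ as an $H^*(BG)$-module,
with a degree shift on each component of $M^\tau$ (the Morse-Bott theorem; see
\cite{Po}, \cite{KK}, \cite{RZ}).
\end{description}

No local system appears in (F4). Indeed, the linearized Reeb flow of a
Sasakian structure is unitary on the contact distribution. Hence the asymptotic
operators are sums of a complex linear operator and a fixed operator on a
trivial line bundle, and their determinant lines are canonically oriented.

We also need the degrees in (F4). For $\alpha=\eta$, the differential of
$\rho_\tau$ is complex linear, with determinant $e^{2\pi\sqrt{-1}r\tau}$ in the
trivialization $\Omega$. The linearized flow of $H$ differs from the reversed
Reeb flow by a shear. So the orbits in $M^\tau$ have mean index of absolute
value $2r\tau$. Since $H^*_{S^1}(M^\tau;\Q)=H^*(M^\tau/S^1;\Q)$, this
contribution to $S^1$-equivariant cohomology lies in degrees $k$ with
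\begin{equation}\label{degrees}
\big|\,|k|-2r\tau\,\big|\leq C,
\end{equation}
where $C$ depends only on $n$. The periods are those $\tau>0$ whose class
modulo $1$ lies in $\Lambda$. Therefore the contributions of all periods
together have dimension
\begin{equation}\label{count}
\tfrac12\beta(M)K+O(1)\quad\text{in degrees }|k|\leq K,
\end{equation}
as $K\to\infty$. Rescaling the contact form changes neither the orbits nor
their indices. For any other admissible $\alpha$, the same count holds with
the mean Betti number of the corresponding Sasakian structure. This is because
$H^1(M;\mathbb Z)=0$, so all trivializations of the canonical bundle of the
symplectization are homotopic.

\subsection{Absence of cancellation}

\begin{proposition}\label{nocancel}
Let $H=\phi(h)$. In each degree, the dimension of $\HF^W_{S^1}(H)$ is the sum
of the contributions (F4) of the critical values in $W$.
\end{proposition}

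\pf Put $b_\tau=\dim H^*(M^\tau/S^1;\Q)$. By (F1), the dimension is at most
the stated sum in each degree. So it suffices to show that the total dimension
is at least $\sum b_\tau$, where $\tau$ runs over the periods with action in
$W$.

An element $(\theta_1,\theta_2)\in T^2$ acts on $M^\tau$ as
$\rho_{\theta_2-\tau\theta_1}$. The circle $\{(\theta,\tau\theta)\}$ acts
trivially, and the quotient circle acts with finite stabilizers. Hence
\[
H^*_{T^2}(M^\tau;\Q)=H^*(M^\tau/S^1;\Q)\otimes\Q[e_1],
\]
and $e_2-\tau e_1$ is multiplication by a class in $H^2(M^\tau/S^1;\Q)$, which
is nilpotent. As $\tau\neq0$, this module is free of rank $b_\tau$ over
$\Q[e_2]$. After tensoring with the field $\Q(e_2)$, the operator $e_1$ has the
single eigenvalue $e_2/\tau$ on it.

These eigenvalues are distinct for distinct periods. Add the critical values
one at a time using (F1). At each step the connecting map commutes with $e_1$,
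so it vanishes over $\Q(e_2)$. Thus $\mathcal A=\HF^W_{T^2}(H)$ is a finitely
generated $\Q[e_2]$-module of rank $\sum b_\tau$. By (F3),
\[
\dim\HF^W_{S^1}(H)\geq\dim\mathcal A/e_2\mathcal A\geq\sum b_\tau.
\qquad\blacksquare
\]

\subsection{Comparison of two Sasakian structures}

\noindent{\bf Proof of Theorem \ref{invariance}:} Consider a second
quasi-regular Fano Sasakian structure on $M$ with the same contact
distribution, and let $\beta'$ be its mean Betti number. Passing to the complex
conjugate structure if necessary, we may assume that the co-orientations agree.
Choose a positive multiple $\alpha$ of its contact form and $\varepsilon>0$
such that $h\leq h_\alpha\leq h/\varepsilon$.

Fix $K$. Take $b>K+C+2$ and $c=3b$, and put
\[
H_s=\phi(h/s)\quad(\varepsilon\leq s\leq1),\qquad H'=\phi(h_\alpha).
\]
Then $H_\varepsilon\leq H'\leq H_1$. Let $a>0$ be smaller than all positive
critical values of these Hamiltonians. Adjusting $b$ slightly, assume that it
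is not a critical value for $H_\varepsilon$, $H'$ or $H_1$. Let $W=(a,b)$. By
(F2), the continuation map from $H_\varepsilon$ to $H_1$ factors as
\begin{equation}\label{factor}
\HF^W_{S^1}(H_\varepsilon)\longrightarrow\HF^W_{S^1}(H')
\longrightarrow\HF^W_{S^1}(H_1).
\end{equation}

The composition is an isomorphism in degrees $|k|\leq K$. Indeed, $H_s$ is the
Hamiltonian associated with $s\eta$. By \eqref{action}, an orbit of $H_s$ with
action in $[b,c)$ comes from a period $\tau\geq b$ of $\eta$. By
\eqref{degrees}, it contributes only to degrees $|k|>K+1$. So (F1) shows that,
in degrees $|k|\leq K$, the group $\HF^{(a,b')}_{S^1}(H_s)$ does not depend on
the regular value $b'\in[b,c)$. Divide $[\varepsilon,1]$ into segments so short
that on each of them some $b'\in[b,c)$ is never critical. On each segment the
continuation map is an isomorphism by (F2), and we compose these isomorphisms.

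For the same reason, all periods of $\eta$ which contribute to degrees
$|k|\leq K$ have $H_1$-action in $W$. By Proposition \ref{nocancel} and
\eqref{count}, the last group in \eqref{factor} has dimension
$\frac12\beta(M)K+O(1)$ in these degrees. By (F1) and (F4), the middle group
has dimension at most $\frac12\beta'K+O(1)$ in these degrees. The error terms
depend only on the two Sasakian structures. Letting $K\to\infty$, we obtain
$\beta(M)\leq\beta'$. The opposite inequality follows by repeating the argument
in the algebraic cone of the second structure.\eop

\section{Sasakian structures on a fixed contact manifold}

\subsection{Finiteness in the Einstein case}\label{s:finite}

The algebraic cone of a Sasaki-Einstein manifold $M$, polarized by its Reeb
field, is a K-semistable Fano cone singularity (\cite{CS1}). Its local volume,
in the sense of birational geometry, is $n^n\Vol(M)/\Vol(S^{2n-1})$
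(\cite{MSY}, \cite{LX}). We use the following result of Xu and Zhuang.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{XZ}}]\label{xz}
Fix $n$ and $\varepsilon>0$. The K-semistable Fano cone singularities of
dimension $n$ and local volume at least $\varepsilon$ form a bounded set. The
set of local volumes of $n$-dimensional klt singularities has no accumulation
point other than $0$.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{main}:} We may assume that a compatible
Sasaki-Einstein structure exists. Then $\pi_1(M)$ is finite. By Claims
\ref{SE} and \ref{approx}, the lift of any such structure to $\tilde M$ is
approximated by quasi-regular Fano structures with the lifted contact
distribution. By Theorem \ref{invariance}, all these structures have the same
mean Betti number $\beta$. Theorem \ref{volume} gives
$\nu(\tilde M)\geq(n^n\beta)^{-n}$ in the limit. This is inequality
\eqref{bound} for $\tilde M$. Hence
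\[
\frac{1}{|\pi_1(M)|\,(n^{n+1}\beta)^n}\leq\frac{\Vol(M)}{\Vol(S^{2n-1})}\leq1,
\]
where the upper bound is Bishop's inequality. Parts (i) and (ii) now follow
from Theorem \ref{xz}.

For (iii), stratify the bases of the finitely many families, and discard the
strata whose fibres are singular away from the vertex. We may then assume that
each base $B$ is smooth and connected, and that the family is smooth over $B$
away from the vertices. We may also assume that it is embedded in
$B\times\C^m$, with the torus acting diagonally, and that no coordinate
vanishes identically on a fibre. The possible Reeb fields form the convex cone
of those $\xi$ which have positive weights on $\C^m$.

Given $b\in B$ and such a $\xi$, intersect the fibre over $b$ with the unit
sphere, equipped with its weighted Sasakian structure. This is a smooth family
of Sasakian manifolds over a connected parameter space. Finally, two Sasakian
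structures with the same cone and the same Reeb field are joined by the convex
combinations of their K\"ahler potentials. So each stratum accounts for at most
one deformation class.\eop

\subsection{An unbounded family}\label{s:example}

\noindent{\bf Proof of Theorem \ref{unbounded}:} Let
$\mathcal G\subset\Lambda^2\C^5$ be the cone over the Grassmannian
$\operatorname{Gr}(2,5)$. It is Cohen-Macaulay of dimension $7$, it is cut out
by quadrics, and its smooth part has a holomorphic volume form of weight $5$.
The dual variety of $\operatorname{Gr}(2,5)$ is another copy of
$\operatorname{Gr}(2,5)$, of codimension $3$. A general pencil of hyperplanes
misses it. Such a pencil gives a linear map $\ell=(\ell_1,\ell_2)$ whose
restriction to $\mathcal G\setminus\{0\}$ is a submersion to $\C^2$.

For a polynomial map $f:\C\to\C^2$ with $f^{-1}(0)=\{0\}$, let
\[
X_f=\{(p,t)\in\mathcal G\times\C\ :\ \ell(p)=f(t)\}.
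\]
This variety has dimension $6$, and $p\neq0$ at all its points except the
origin. So it is smooth away from the origin. It is Cohen-Macaulay, and hence
normal.

Let $X_k$ correspond to $f=(t^k,0)$. It is invariant under the $\C^*$-action
with weight $k$ on $p$ and weight $1$ on $t$. By adjunction, its smooth part
has a holomorphic volume form of weight $5k+1-2k=3k+1$. Therefore $X_k$ is the
algebraic cone of a Fano Sasakian manifold $M_k$ of dimension $11$.

We show that all $M_k$ are contactomorphic. Fix $k$, and for $s\in[0,1]$ put
\[
f_s(t)=\delta\,\big((1-s)t^k,\ st\big).
\]
If $\delta>0$ is small, each $X_{f_s}$ is transversal to the unit sphere.
Indeed, by homogeneity, the maps $\ell:T_p\mathcal G\to\C^2$, $p\neq0$, have
uniformly bounded right inverses. At a point $(p,t)$ of $X_{f_s}$ on the
sphere, choose $w\in T_p\mathcal G$ with $\ell(w)=tf_s'(t)-f_s(t)$ and
$|w|=O(\delta)$. The vector $(p+w,t)$ is tangent to $X_{f_s}$ and transversal
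to the sphere.

We obtain a smooth family of compact strictly pseudoconvex hypersurfaces. By
Gray's stability theorem they are contactomorphic. For $s=0$ we have
$X_{f_0}\cong X_k$, by rescaling $p$, and the hypersurface is $M_k$. For $s=1$
the variety is the cone $\mathcal G\cap\{\ell_1=0\}$, and the hypersurface is
the unit sphere of a Hermitian norm on it. Its contact type depends neither on
the norm nor on $k$.

It remains to check that the $X_k$ are unbounded. The singular scheme of
$X_k\subset\C^{11}$ is defined by the $5\times5$ minors of the Jacobian matrix.
On $\{p=0\}$ the rows coming from the quadrics vanish, and only two rows are
left. So the singular scheme contains the scheme $X_k\cap\{p=0\}$, which is
$\operatorname{Spec}\C[t]/(t^k)$. Its length is therefore at least $k$. In a
bounded family of isolated singularities this length is bounded.\eop

\begin{remark}
The example illustrates Theorem \ref{invariance}. The quotients
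$M_k^\zeta/S^1$ are a hyperplane section of $\operatorname{Gr}(2,5)$ for
$\zeta=1$, and a linear section of codimension $2$ for each of the other $k$-th
roots of unity. Their total Betti numbers are $8$ and $6$. Hence
\[
\beta(M_k)=\frac{8+6(k-1)}{3k+1}=2
\]
for every $k$, although $r$ and $\Lambda$ are unbounded.
\end{remark}

\end{document}
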